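\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bb}{\mathbf{b}}

\title[Powers of an arbitrary real number]{On the fractional parts of powers of an arbitrary real number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $\|\cdot\|$ for the distance to the nearest integer. Mahler and Szekeres proved that $\|x^n\|^{1/n}$ tends to $1$ for almost every $x>1$. We show that, for \emph{every} transcendental $x>1$, this holds along a set of integers of density one, and along almost all primes. The result extends to linear recurrences and yields a characterization of algebraic numbers. We also prove that every $x>1$ which is not a root of an integer satisfies $\min_{n\le N}\|x^n\|>\exp(-N(\log N)^6)$ for infinitely many $N$, and we answer a question of Bugeaud, Liao and Rams on uniform approximation.
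\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\|\cdot\|$ stands for the distance to the nearest integer. It is usually very hard to say how small $\|x^n\|$ can be for a prescribed real number $x>1$. A question going back to Hardy asks whether this quantity can tend to $0$ when $x$ is transcendental, and it is open even for $x=\e$; see \cite{Bu}. Mahler \cite{Ma53} proved a bound of the form $\|\e^n\|>n^{-cn}$, while the conjectured bound $\|\e^n\|>\e^{-cn}$ remains out of reach; see \cite{Wa04}.

Two classes of numbers are better understood. In 1967, Mahler and Szekeres \cite{MS} showed that
\begin{equation}\label{MS}
\lim_{n\to\infty}\|x^n\|^{1/n}=1
\end{equation}
for Lebesgue almost every $x>1$. Ten years earlier, Mahler \cite{Ma57} had obtained \eqref{MS} for the rational numbers $x>1$ which are not integers. In 2004, Corvaja and Zannier \cite{CZ} deduced from the Subspace Theorem that an algebraic number $x>1$ satisfies \eqref{MS} unless one of its powers is a Pisot number. (The integers $2,3,\ldots$ count as Pisot numbers.)

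For transcendental numbers, \eqref{MS} can fail badly. Bugeaud and Dubickas \cite{BD} found uncountably many $x$ for which $(\|x^n\|^{1/n})_{n\ge1}$ is dense in $[0,1]$. They also showed that, for each $b>1$, the numbers $x$ such that $\|x^n\|<b^{-n}$ infinitely often form a set of full Hausdorff dimension. Bugeaud, Liao and Rams \cite{BLR} extended this to arbitrary targets. In the other direction, a classical theorem of Pisot \cite{Pi} implies that $\sum\|x^n\|^2$ diverges for every transcendental $x>1$, so that \eqref{MS} always holds along some subsequence.

Our purpose is to prove lower bounds which, like Pisot's, require no Diophantine assumption on $x$. The first one says that the failure of \eqref{MS} is always confined to a negligible set of exponents.

\begin{thm}\label{main}
Let $x>1$ be a transcendental number. For all real numbers $\xi\ne0$, $y$ and $\epsilon>0$, the set
\[
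\{n\ge1:\ \|\xi x^n-y\|<\e^{-\epsilon n}\}
\]
has natural density zero. The primes in this set have relative density zero among all primes.
\end{thm}

We know of no earlier proof of this even for the sequence $(\pi^n)_{n\ge1}$. Together with \cite{CZ}, it gives a statement covering all real numbers.

\begin{cor}
Let $x>1$ be a real number. Then \eqref{MS} holds along a set of integers of density one if and only if no power of $x$ is a Pisot number.
\end{cor}

Theorem \ref{main} is sharp in two respects. It characterizes the transcendental numbers, and there is no rate of convergence valid for all of them.

\begin{prop}\label{sharp}
{\rm (i)} For every real algebraic $x>1$, there are $\xi>0$ and $\epsilon>0$ such that $\|\xi x^n\|<\e^{-\epsilon n}$ on a set of positive upper density.

{\rm (ii)} For every function $\phi(N)$ tending to $0$, there is a transcendental $x>1$ such that $\#\{n\le N:\|x^n\|<\e^{-n}\}>\phi(N)N$ for infinitely many $N$.
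\end{prop}

We prove Theorem \ref{main} in the wider setting of linear recurrences. No dominant root is needed.

\begin{thm}\label{general}
Let $u_n=P_1(n)x_1^n+\cdots+P_s(n)x_s^n$ be a sequence of real numbers, where the $P_i$ are non-zero complex polynomials and the $x_i$ are non-zero complex numbers. Assume that $x_1$ is transcendental, that $|x_1|\ge1$, and that no quotient $x_i/x_1$ with $i\ge2$ is a root of unity. Then, for every $\epsilon>0$, the set
\[
\{n\ge1:\ \|u_n\|<\e^{-\epsilon n}\}
\]
has density zero, and the primes in it have relative density zero.
\end{thm}

The main step is a transcendence criterion. We denote by $h$ the absolute logarithmic Weil height.

\begin{thm}\label{criterion}
Let $x$ be a transcendental complex number, $k\ge1$ an integer and $\kappa>0$. Let $\mathcal D(N)$ be the set of integers $1\le d\le N$ for which there is an algebraic number $\lambda$ of degree at most $k$ with
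\[
h(\lambda)\le\frac{\kappa N}{24k^{12}}\quad\text{and}\quad|\lambda x^{-d}-1|\le\e^{-\kappa N}.
\]
Then $\#\mathcal D(N)=o(N)$.
\end{thm}

The two theorems are linked as follows. Hankel determinants, used as by Pisot and by Davenport and Schmidt \cite{DS} (see also \cite{BB}), turn a long arithmetic progression of exceptional exponents with difference $d$ into a good algebraic approximation to $x^d$. This alone is no contradiction, since $x$ may be a Liouville number. However, the theorems of Szemer\'edi \cite{Sz} and of Green and Tao \cite{GT} supply such approximations for a positive proportion of all $d$, and Theorem \ref{criterion} forbids this. To prove the criterion, we use Bogolyubov's lemma to extract one exceptionally good approximation from those available at a given scale. We then play it against the approximations at a much larger scale, in the spirit of the Thue--Siegel principle \cite{Bo}.

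The criterion also applies to sparse exponents. For $s\ge2$, Baker \cite{Ba} proved that $\|x^{n^s}\|$ tends to $0$ for a set of $x$ of full dimension. The speed of this convergence is limited.

\begin{cor}\label{powers}
For each integer $s\ge2$ there is a constant $C_s$ such that, for every transcendental $x>1$, we have $\|x^{n^s}\|>x^{-C_sn^s}$ for all $n$ outside a set of density zero.
\end{cor}

\bigskip

We turn to uniform approximation. For $B>1$ and a real sequence $y=(y_n)_{n\ge1}$, put
\[
F(B,y):=\Big\{x>1:\ \min_{1\le n\le N}\|x^n-y_n\|<B^{-N}\ \text{for all large }N\Big\}.
\]
It is shown in \cite{BLR} that this set has full Hausdorff dimension. For $y=0$, our next theorem says that a slightly faster rate is possible only for trivial reasons.

\begin{thm}\label{unif}
Let $x>1$ be a real number such that $x^n\notin\Z$ for all $n\ge1$. Then there are infinitely many $N$ such that
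\[
\|x^n\|>\exp\big(-N(\log N)^6\big)\quad\text{for all }1\le n\le N.
\]
\end{thm}

Liouville's inequality gives only $\exp(-cN^2)$. The proof of Theorem \ref{unif} rests on an estimate for simultaneous linear forms in logarithms. It differs from those of Loxton \cite{Lo} in that the forms have very different sizes and each one receives its own weight. Such weights go back to Thue, Siegel and Roth, and they are central to the recent work \cite{OA} on the irrationality exponent of $\pi$. We combine them with Laurent's interpolation determinants \cite{La} and Philippon's zero estimate \cite{Ph}.

We expect that $(\log N)^6$ can be replaced by a constant depending on $x$, but we have not been able to prove it. The problems of Hardy and Mahler recalled above also remain open.

Finally, Bugeaud, Liao and Rams \cite[Theorem 5]{BLR} bounded from below the local dimension of $F(B,y)$ at a point $v$ (the restriction $v>B$ is implicit there), and left open whether their bound is exact. It is, as in the case of $\beta$-expansions \cite{BuLi}.

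\begin{thm}\label{dimension}
For every $B>1$, every real sequence $y$ and every $v>1$, we have
\[
\lim_{\epsilon\to0}\dim_H\big([v-\epsilon,v+\epsilon]\cap F(B,y)\big)=\left(\frac{\max\{0,\log v-\log B\}}{\log v+\log B}\right)^2 .
\]
\end{thm}

\bigskip
\section{Basic tools}

We write $|F|_1$ for the sum of the absolute values of the coefficients of a polynomial $F$, and $M(F)$ for its Mahler measure. In one variable, $M(F)\le|F|_1\le2^{\deg F}M(F)$. We use the following facts from \cite[Chapter 3]{Wa00}. We have $h(\alpha^l)=|l|h(\alpha)$ for $l\in\Z$, and
\begin{equation}\label{height}
h(F(\alpha_1,\ldots,\alpha_r))\le\log|F|_1+\sum_{i=1}^r(\deg_{z_i}F)\,h(\alpha_i)
\end{equation}
for non-zero $F\in\Z[z_1,\ldots,z_r]$. Liouville's inequality states that a non-zero algebraic number $\alpha$ of degree at most $K$ satisfies $|\alpha|\ge\e^{-Kh(\alpha)}$.

We also use Siegel's lemma: a system of $p$ homogeneous linear equations in $q>p$ unknowns, with integer coefficients bounded by $H\ge1$, has a non-zero integer solution bounded by $(qH)^{p/(q-p)}$.

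The first two lemmas come from additive combinatorics.

\begin{lem}[Bogolyubov, Ruzsa]\label{bog}
For every $\delta>0$ there are $r_0\in\mathbb N$ and $c>0$ with the following property. If $\mathcal D\subset\{1,\ldots,N\}$ has at least $\delta N$ elements, then $\mathcal D+\mathcal D-\mathcal D-\mathcal D$ contains a set
\[
\mathcal Q=\{l_1g_1+\cdots+l_rg_r:\ l_i\in\Z,\ |l_i|\le L_i\}
\]
with $r\le r_0$ and $\#\mathcal Q\ge cN$, where the $g_i$ and $L_i$ are positive integers.
\end{lem}

\begin{proof}
In $\Z/p\Z$, with $p$ a prime between $6N$ and $12N$, this is standard; see \cite{Ru} or \cite[Chapter 4]{TV}. Discard the trivial generators and represent the others by integers in $[-2N,2N]$. Adding one generator at a time shows that the inclusion holds in $\Z$.
\end{proof}

\begin{lem}\label{diff}
Let $\mathcal E$ be a set of positive integers which has positive upper density, or which contains a set of primes of positive relative upper density. Fix $L\ge3$, and let $\Delta(N)$ be the set of positive differences of $L$-term arithmetic progressions in $\mathcal E\cap[N/2,N]$. Then $\limsup\#\Delta(N)/N>0$.
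\end{lem}

\begin{proof}
For some $\delta>0$ and infinitely many $N$, the set $\mathcal E\cap[N/2,N]$ contains at least $\delta N$ integers in the first case, and at least $\delta N/\log N$ primes in the second. Implied constants below depend only on $\delta$ and $L$.

In the first case, the counting form of Szemer\'edi's theorem \cite[Proposition 2.3]{GT} gives $\gg N^2$ progressions, and at most $N$ of them share a given difference.

In the second case, suppose that $\#\Delta(N)=o(N)$. Let $W$ be the product of the primes up to $w(N)$, where $w(N)\to\infty$ slowly enough for \cite{GT} to apply and for $W\#\Delta(N)=o(N)$ to hold. Choose a class $b$ modulo $W$ containing at least $\delta N/(\varphi(W)\log N)$ of our primes. We apply \cite[Proposition 9.1]{GT} to this class, as in \cite[Section 11]{GT}. It provides a prime $N'\asymp N/W$ and a function $F\ge0$ on $\Z/N'\Z$, with mean $\gg1$, which is bounded by an $L$-pseudorandom measure. The support of $F$ lies in an interval of length less than $N'/2$ and consists of integers $n$ with $Wn+b\in\mathcal E\cap[N/2,N]$. Set
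\[
A(d)=\frac1{N'}\sum_{n\bmod N'}\ \prod_{j=0}^{L-1}F(n+jd).
\]
By \cite[Theorem 3.5]{GT}, the mean of $A$ is $\gg1$. The linear forms condition \cite[Definition 3.1]{GT}, applied to the forms $n+jd$ and $n'+jd$, shows that the mean of $A^2$ is at most $1+o(1)$. Hence $A(d)>0$ for $\gg N'$ values $|d|<N'/2$. Each non-zero one gives $W|d|\in\Delta(N)$, so $\#\Delta(N)\gg N/W$, a contradiction.
\end{proof}

The next lemma produces a polynomial with prescribed support whose value at a given point is small, but not too small.

\begin{lem}\label{poly}
There is an absolute constant $c_0$ with the following property. Let $T,L\ge1$ be integers, let $J\subset\{0,\ldots,L\}$ have at least $4T$ elements, and let $\zeta\in\C$ be such that $\eta=|\zeta-1|$ satisfies $0<\eta^T\le\e^{-c_0L}$. Then there is a polynomial $C(z)=\sum_{j\in J}c_jz^j$ with integer coefficients such that
\[
|C|_1\le\e^{c_0L}\quad\text{and}\quad\e^{-c_0L}\eta^{2T}\le|C(\zeta)|\le\e^{c_0L}\eta^{T}.
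\]
\end{lem}

\begin{proof}
All implied constants are absolute. We have $T\le L$, so $\eta\le1/2$ if $c_0\ge1$. The operator $\partial_i=\frac{z^i}{i!}\frac{d^i}{dz^i}$ multiplies $z^j$ by $\binom ji$, which is at most $2^L$ for $j\in J$. It thus preserves the integer polynomials supported on $J$, and it turns a zero of order $t\ge i$ at $1$ into a zero of order exactly $t-i$.

By Siegel's lemma, some non-zero integer polynomial supported on $J$, with coefficients $\e^{O(L)}$, vanishes at $1$ to order at least $2T$. After applying a suitable $\partial_i$, we get such a polynomial $C_0$ for which the order is exactly $2T$. Write $C_0=(z-1)^{2T}S$. Then $S(1)$ is a non-zero integer and $|S|_1\le2^LM(C_0)=\e^{O(L)}$.

For $i<T$, the polynomial $\partial_iC_0$ vanishes at $1$ to order greater than $T$. Hence
\[
\beta:=\max_{0\le i<T}|\partial_iC_0(\zeta)|\le\e^{O(L)}\eta^T .
\]
Leibniz's rule, applied to $S=(z-1)^{-2T}C_0$, gives $|S^{(i)}(\zeta)|/i!\le\e^{O(L)}\beta\eta^{-2T-i}$ for $i<T$. For $i\ge T$ we use the trivial bound $\e^{O(L)}$. The Taylor expansion of $S$ at $\zeta$ now yields
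\[
1\le|S(1)|\le\e^{O(L)}\big(\beta\eta^{-2T}+\eta^T\big).
\]
If $c_0$ is large enough, then $\beta\ge\e^{-c_0L}\eta^{2T}$, and one of the $\partial_iC_0$ has the required properties.
\end{proof}

Lastly, we quote a special case of Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}, for the group $G=\C^d\times\C^\times$ embedded in $(\mathbb P^1)^{d+1}$.

\begin{lem}[Philippon]\label{zero}
Let $\Sigma$ be a finite subset of $G$ containing the identity, and let $T_0,\ldots,T_d$ be positive integers. Suppose that a non-zero polynomial $\Phi(z_1,\ldots,z_d,Y)$, of degree at most $T_j$ in $z_j$ and at most $T_0$ in $Y$, vanishes at every sum in $G$ of $d+1$ elements of $\Sigma$. Then there is a subgroup $G'=E\times G''\ne G$, where $E$ is a subspace of $\C^d$ and $G''$ is $\{1\}$ or $\C^\times$, such that the number of classes modulo $G'$ met by $\Sigma$ is at most
\[
\frac{(d+1)!}{(\dim E)!}\;T_0\prod_{1\le j\le d,\ j\notin J'}T_j .
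\]
Here $J'$ is any set of indices such that $(z_j)_{j\in J'}$ is a system of coordinates on $E$.
\end{lem}

\bigskip
\section{A transcendence criterion}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $\#\mathcal D(N)\ge\delta N$ for all $N$ in an infinite set $\mathcal N$, with $\delta>0$. Let $r_0$ and $c$ be given by Lemma \ref{bog}.

\smallskip
{\bf Multiplicative structure}: Let $N\in\mathcal N$ be large, put $W=\kappa N$, and let $\mathcal Q\subset[-2N,2N]$ be the set which Lemma \ref{bog} associates with $\mathcal D(N)$. Write each $d\in\mathcal Q$ as $d_1+d_2-d_3-d_4$ with $d_i\in\mathcal D(N)$, and combine the four approximations accordingly. We obtain a number $\lambda_d$ of degree at most $k^4$ with
\begin{equation}\label{lambda}
h(\lambda_d)\le\frac{W}{6k^{12}},\qquad|\lambda_dx^{-d}-1|\le5\e^{-W}.
\end{equation}
If $d$, $d'$ and $d+d'$ belong to $\mathcal Q$, then $\lambda_d\lambda_{d'}\lambda_{d+d'}^{-1}-1$ has degree at most $k^{12}$, height at most $W/(2k^{12})+\log2$ and modulus at most $16\e^{-W}$. By Liouville's inequality, it is zero. Setting $\gamma_i=\lambda_{g_i}$, we deduce that
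\begin{equation}\label{hom}
\lambda_{l_1g_1+\cdots+l_rg_r}=\gamma_1^{l_1}\cdots\gamma_r^{l_r}\qquad(0\le l_i\le L_i).
\end{equation}
Since $L_ig_i\in\mathcal Q$, this gives
\begin{equation}\label{gen}
h(\gamma_i)\le W/L_i,\qquad g_i\le2N/L_i .
\end{equation}

\smallskip
{\bf One very good approximation}: Put
\[
K=k^{4r_0+4},\qquad q=20r_0K,\qquad c_1=c\,(2q)^{-r_0},
\]
and let $A$ be a large constant, depending only on $K$, $c_1$ and $\kappa$. As $\prod(2L_i+1)\ge cN$, the largest $L_i$ tends to infinity with $N$. Take $g=g_i$ and $\mu=\gamma_i$ for this index and for one sufficiently large $N\in\mathcal N$. By \eqref{lambda} and \eqref{gen}, the number $\zeta=x^g/\mu$ satisfies
\begin{equation}\label{anchor}
|\zeta-1|=\e^{-w}\quad\text{with}\quad w\ge A\,(g+h(\mu)).
\end{equation}
Here $w$ is finite because $x$ is transcendental. From now on, $g$, $\mu$ and $w$ are fixed.

\smallskip
{\bf A much larger scale}: We let $N$ tend to infinity in $\mathcal N$; the symbols $W$, $\mathcal Q$, $\lambda_d$, $g_i$, $L_i$, $\gamma_i$ now refer to this new $N$. The set
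\[
\mathcal Q'=\{l_1g_1+\cdots+l_rg_r:\ l_i\in\Z,\ 0\le l_i\le L_i/q\}\subset[0,2N]
\]
has at least $c_1N$ elements, because $(2q)^r$ of its translates cover $\mathcal Q$. Put
\[
T=\lfloor W/(3w)\rfloor,\qquad L=\lceil20T/c_1\rceil .
\]
By \eqref{anchor}, we have
\begin{equation}\label{Lsmall}
L\le L\,(g+h(\mu))\le\frac{7W}{c_1A}.
\end{equation}
In particular $g(L+1)\le N$ if $A$ is large. The integers of $[0,2N]$ are then covered by at most $3N/L$ progressions with difference $g$ and $L+1$ terms. One of them contains at least $c_1L/3\ge4T$ elements of $\mathcal Q'$. Let $d_0$ be the least of these elements, and let $J$ be the set of $j\in\{0,\ldots,L\}$ with $d_0+gj\in\mathcal Q'$.

We have $|\zeta-1|^T=\e^{-W/3+O(w)}$. By \eqref{Lsmall}, Lemma \ref{poly} applies if $A$ is large, and gives a polynomial $C=\sum_{j\in J}c_jz^j$. Consider the algebraic number
\[
\Gamma=\lambda_{d_0}^{-1}\sum_{j\in J}c_j\,\lambda_{d_0+gj}\,\mu^{-j}.
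\]
By \eqref{lambda}, $|\Gamma-C(\zeta)|\le\e^{O(L)-W}$, whereas
\[
\e^{-c_0L-2W/3}\le|C(\zeta)|\le\e^{c_0L+w-W/3}.
\]
The implied constant is absolute. Hence, for $A$ and then $N$ large enough,
\begin{equation}\label{Gamma}
0<|\Gamma|\le\e^{-W/4}.
\end{equation}

On the other hand, \eqref{hom} shows that $\lambda_{d_0}\Gamma$ is an integer polynomial in $\gamma_1,\ldots,\gamma_r,\mu^{-1}$, of degree at most $L_i/q$ in $\gamma_i$ and at most $L$ in $\mu^{-1}$. Likewise, $\lambda_{d_0}$ is a monomial of degree at most $L_i/q$ in $\gamma_i$. Thus $\Gamma$ has degree at most $K$, and \eqref{height}, \eqref{gen} and \eqref{Lsmall} give
\[
h(\Gamma)\le\frac{2r_0W}{q}+Lh(\mu)+c_0L\le\frac{W}{5K}
\]
if $A$ is large. Liouville's inequality yields $|\Gamma|\ge\e^{-W/5}$, contrary to \eqref{Gamma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{powers}]
Put $t=2^s+1$ and $C_s=26\cdot2^st$. Suppose that, for infinitely many $X$, the inequality fails for at least $\delta X$ integers $n\in[X/2,X]$. Let $N=tX^s$. By Hua's asymptotic formula in Waring's problem \cite[Chapter 2]{Va}, each $d\le N$ has $O(X^{t-s})$ representations as a sum of $t$ positive $s$-th powers. Hence $\gg N$ integers $d\le N$ can be written as $n_1^s+\cdots+n_t^s$ with all $n_i$ among our exceptional integers. For such $d$, the product $\lambda$ of the integers nearest to the $x^{n_i^s}$ satisfies $h(\lambda)\le N\log x+1$ and $|\lambda x^{-d}-1|\le2tx^{-26N}$. This contradicts Theorem \ref{criterion} with $k=1$ and $\kappa=25\log x$.
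\end{proof}

\bigskip
\section{Asymptotic approximation}

Theorem \ref{main} is the case $u_n=\xi x^n-y$ of Theorem \ref{general}, with $x_1=x$ and, if $y\ne0$, $x_2=1$. We now prove the general statement.

\begin{proof}[Proof of Theorem \ref{general}]
Write $x=x_1$, $m_i=1+\deg P_i$ and $r=m_1+\cdots+m_s$. Choose $C\ge1$ such that $|x_i|\le\e^C$ for all $i$ and $|u_n|+1\le\e^{Cn}$ for all $n\ge1$. Fix an integer $k$ with
\begin{equation}\label{k}
(k+1-r)\,\epsilon/2>Cr,
\end{equation}
and put $\kappa=\epsilon/(4k)$. Let $L>2(k+r)$ be a large integer, depending only on these data, and let $N$ be large in terms of $L$.

Denote by $\mathcal E$ the set in the theorem. Suppose that $\mathcal E\cap[N/2,N]$ contains the integers $n_0+jd$ for $0\le j\le2L$, where $d\ge1$, and that
\begin{equation}\label{sep}
|(x_i/x)^d-1|\ge1/N\qquad(2\le i\le s).
\end{equation}
We claim that $d$ belongs to the set $\mathcal D(N)$ of Theorem \ref{criterion}. This suffices. Indeed, no $x_i/x$ with $i\ge2$ is a root of unity, so \eqref{sep} fails for only $o(N)$ integers $d\le N$, by equidistribution when $|x_i|=|x|$ and trivially otherwise. The claim and Theorem \ref{criterion} then show that the progressions of $2L+1$ terms in $\mathcal E\cap[N/2,N]$ have only $o(N)$ differences, and we conclude by Lemma \ref{diff}.

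\smallskip
{\bf A recurrence of small order and small height}: Put $v_j=u_{n_0+jd}$, and let $a_j$ be the integer nearest to $v_j$. For $0\le j\le2L$ we have
\[
|a_j|,|v_j|\le\e^{CN},\qquad|a_j-v_j|\le\e^{-\epsilon N/2}.
\]
Define two linear forms on the complex polynomials of degree at most $2L$ by $\ell(z^j)=a_j$ and $\ell'(z^j)=v_j$.

Consider the matrices $(a_{i+j})$ and $(v_{i+j})$, where $0\le i\le k$ and $0\le j\le2L-k$. The second has rank at most $r$, since $(v_j)$ satisfies a linear recurrence of order $r$. Expand a minor of order $k+1$ of the first by writing each row as a row of the second plus an error. Only the terms with at most $r$ rows of the second matrix survive, so the minor has modulus at most
\[
2^{k+1}(k+1)!\,\e^{CNr}\,\e^{-(k+1-r)\epsilon N/2}.
\]
By \eqref{k}, this is less than $1$, and the minor vanishes. Hence there is a non-zero $R_1\in\Q[z]$ of degree at most $k$ with
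\[
\ell(z^jR_1)=0\qquad(0\le j\le2L-k).
\]

Next, Siegel's lemma gives a non-zero $R_2\in\Z[z]$ of degree at most $L$ with
\[
\ell(z^jR_2)=0\quad(0\le j\le k+r),\qquad|R_2|_1\le\e^{C_1N/L},
\]
where $C_1$ does not depend on $L$ or $N$. Let $R\in\Z[z]$ be a primitive greatest common divisor of $R_1$ and $R_2$. Then
\begin{equation}\label{R}
\deg R\le k,\qquad M(R)\le M(R_2)\le\e^{C_1N/L}.
\end{equation}
We can write $R=U_1R_1+U_2R_2$ with $U_1,U_2\in\Q[z]$, $\deg U_1\le L$ and $\deg U_2\le k$. Since $L+r\le2L-k$, it follows that
\begin{equation}\label{ann}
\ell(z^jR)=0\qquad(0\le j\le r).
\end{equation}

\smallskip
{\bf A root close to $x^d$}: The polynomial
\[
H(z)=(z-x^d)^{m_1-1}\prod_{i=2}^s(z-x_i^d)^{m_i}
\]
has degree $r-1$. Evaluated at the shift operator, it maps the sequence $(v_j)$ to the sequence $(\gamma x^{jd})$, where
\[
\gamma=p\,(m_1-1)!\,(dx^d)^{m_1-1}x^{n_0}\prod_{i=2}^s(x^d-x_i^d)^{m_i}
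\]
and $p$ is the leading coefficient of $P_1$. Thus $\ell'(RH)=\gamma R(x^d)$, while $\ell(RH)=0$ by \eqref{ann}. From $|x|\ge1$ and \eqref{sep} we get $|\gamma|\ge|p|N^{-r}$. As $d\le N/L$, we obtain
\[
|p|N^{-r}|R(x^d)|\le|R|_1|H|_1\,\e^{-\epsilon N/2}\le2^{k+r}\e^{(C_1+Cr)N/L}\,\e^{-\epsilon N/2}.
\]
So $|R(x^d)|\le\e^{-\epsilon N/4}$ if $L$ is large. The integer polynomial $R$ is therefore not constant, and it has a root $\lambda$ with
\[
|\lambda x^{-d}-1|\le|\lambda-x^d|\le\e^{-\kappa N}.
\]
By \eqref{R}, $\lambda$ has degree at most $k$ and height at most $C_1N/L$. This is at most $\kappa N/(24k^{12})$ if $L$ is large, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
(i) Let $D$ be the degree of $x$. By Minkowski's theorem, there is $\beta>1$ in $\Q(x)$ such that $\beta$ and $\beta x$ are algebraic integers whose images under the other $D-1$ embeddings have modulus at most $1/4$. Taking traces, we get
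\[
\|m\beta^Lx^j\|<D\,2^{-L}\qquad(1\le m\le2^L,\ 0\le j\le L).
\]
Define $N=N(L)\asymp L$ by $x^N\le(3\beta/2)^L<x^{N+1}$. Let $U_L$ be the open set of $\xi>0$ such that $\|\xi x^n\|<D\,2^{-L}$ for $N\le n\le N+L$. It contains the points $m\beta^Lx^{-N}$ with $1\le m\le2^L$, whose spacing is $\asymp(2/3)^L$. By Baire's theorem, some $\xi$ lies in infinitely many $U_L$, and it has the required property for $\epsilon$ small enough.

(ii) For each $N_0$, the set of $x>1$ for which the inequality holds with some $N\ge N_0$ is open. It is dense, because it contains $a^{1/g}$ for all integers $a\ge2$ and $g\ge1$. By Baire's theorem, the intersection of these sets is residual, so it contains transcendental numbers.
\end{proof}

\bigskip
\section{Uniform Diophantine approximation}

\begin{proof}[Proof of Theorem \ref{unif}]
Suppose that the conclusion fails. Then, for every large $N$, there are positive integers $n\le N$ and $a$ with $a=x^n(1+\eta)$ and $0<|\eta|\le\exp(-N(\log N)^6)$.

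\smallskip
{\bf A chain of approximations}: We choose such approximations
\[
a_j=x^{n_j}(1+\eta_j),\qquad|\eta_j|=\e^{-w_j}\qquad(j\ge1)
\]
inductively. The first corresponds to a very large value of $N$, and the $(j+1)$-th to $N=\lceil3w_j(\log w_j)^{-6}\rceil$. Put $m=\lfloor\log w_1\rfloor$, which we may assume to be as large as we wish in terms of $x$. Then
\begin{equation}\label{chain}
n_1\le\e^{m+1},\qquad w_{j+1}\ge2w_j,\qquad n_{j+1}\le4w_j/m^6 .
\end{equation}

\smallskip
{\bf Choice of a lattice}: Equip $\mathbb R^m$ with the norm $|\bb|=(\sum n_j^2b_j^2)^{1/2}$. The lattice
\[
\Lambda_0=\{\bb\in\Z^m:\ b_1n_1+\cdots+b_mn_m=0\}
\]
has determinant at most $\sqrt m\,n_1\cdots n_m$. For $\bb\in\Lambda_0$, set
\[
f(\bb)=\prod_{j=1}^ma_j^{b_j}=\prod_{j=1}^m(1+\eta_j)^{b_j}.
\]
For a subgroup $\Lambda$ of $\Lambda_0$, let $J(\Lambda)$ be the set of indices which occur as the position of the first non-zero coordinate of an element of $\Lambda$. The $b_j$ with $j\in J(\Lambda)$ form a system of coordinates on the span of $\Lambda$. On this span, any other $b_i$ is a linear combination of those with $j<i$. Put
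\[
A=60\log(2x),\qquad\Theta=5Am^5,\qquad\Pi(\Lambda)=\det\Lambda\prod_{j\in J(\Lambda)}\frac{\Theta}{w_j},
\]
so that $\Pi(\{0\})=1$. We have $J(\Lambda_0)=\{1,\ldots,m-1\}$, and \eqref{chain} gives
\[
\Pi(\Lambda_0)\le\sqrt m\,\e^{m+1}(20A/m)^{m-1}<1 .
\]
Fix a subgroup $\Lambda$ of $\Lambda_0$ with $\Pi(\Lambda)<1$ and of least possible rank $d$. Then $1\le d\le m-1$. We write $J=J(\Lambda)$.

\begin{lem}\label{nontrivial}
The function $f$ is not identically $1$ on $\Lambda$.
\end{lem}

\begin{proof}
Let $j=\max J$. The projection of $\Lambda$ to the first $j-1$ coordinates has kernel $\Z\bb$, for some $\bb$ with $b_j\ne0$. Its image is a lattice of integer points, so it has determinant at least $1$. Hence $|\bb|\le\det\Lambda\le w_j^m$. Since $m\le\log w_j$, it follows from \eqref{chain} that
\[
|\log f(\bb)|\ge\tfrac12\e^{-w_j}-2mw_j^m\e^{-2w_j}>0 .\qedhere
\]
\end{proof}

We now keep all of this fixed, let $D$ tend to infinity, and put
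\[
T_j=\lfloor Am^{3/2}D/w_j\rfloor .
\]

\begin{lem}\label{aux}
For large $D$, there is a non-zero polynomial $\Phi$ in the variables $(b_j)_{j\in J}$ and $Y$, of degree at most $T_j$ in $b_j$ and at most $5$ in $Y$, which vanishes at $(\bb,f(\bb))$ for all $\bb\in\Lambda$ with $|\bb|\le D$.
\end{lem}

\begin{proof}
Let $X=\{\bb\in\Lambda:|\bb|\le D\}$, $U=\sqrt m\,D$ and $V=AU$. On $X$ we have $\sum|b_j|\le\sum n_j|b_j|\le U$. Give the variable $b_j$ the weight $w_j$, and let $\mathcal P(Z)$ be the space of restrictions to the span of $\Lambda$ of the polynomials of weighted degree at most $Z$. Since the weights increase, the monomials in $(b_j)_{j\in J}$ of weighted degree at most $Z$ form a basis of $\mathcal P(Z)$. Hence $\dim\mathcal P(Z)\sim Z^d/(d!\prod_{j\in J}w_j)$. As $(1+1/d)^d<3$, we have
\begin{equation}\label{dims}
\dim\mathcal P((d+1)V)\le3\dim\mathcal P(dV)
\end{equation}
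for large $D$.

For a multi-index $\tau$, write $w(\tau)=\sum w_j\tau_j$ and $\binom\bb\tau=\prod\binom{b_j}{\tau_j}$. Consider the $S=6\dim\mathcal P(dV)$ functions
\[
\varphi_{\tau,l}(\bb)=\binom\bb\tau f(\bb)^l,
\]
where $\tau$ is supported on $J$, $w(\tau)\le dV$ and $0\le l\le5$. It is enough to show that they are linearly dependent on $X$.

We use the bound $|\binom bt|\le2^{|b|+t}$, valid for all integers $b$ and $t\ge0$. Since $\sum\tau_j\le dV/w_1\le U$, we have $|\binom\bb\tau|\le4^U$ on $X$. In the binomial expansion
\[
f(\bb)^l=\sum_\sigma\binom{l\bb}\sigma\eta_1^{\sigma_1}\cdots\eta_m^{\sigma_m},
\]
the terms with $w(\sigma)>V$ contribute at most
\[
2^{5U}\e^{-V/2}\prod_{j=1}^m\big(1-2\e^{-w_j/2}\big)^{-1}\le2^{5U+1}\e^{-V/2}.
\]
On $X$, each $\varphi_{\tau,l}$ is therefore the sum of an element of $\mathcal P((d+1)V)$ bounded by $2^{8U}$ and of an error bounded by $2^{8U}\e^{-V/2}$.

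Take a minor of order $S$ of the matrix $(\varphi_{\tau,l}(\bb))$, whose columns are indexed by $X$, and expand it according to this decomposition of the rows. By \eqref{dims}, every non-zero term has at least $S/2$ rows of errors. So the minor has modulus at most $(2S\,2^{8U}\e^{-V/4})^S$. The column indexed by $\bb$ becomes integral after multiplication by $\prod a_j^{5|b_j|}\le(2x)^{5U}$. Since $S=O(D^d)$ and $\e^{V/4}=(2x)^{15U}$, we have
\[
2S\,2^{8U}(2x)^{5U}\e^{-V/4}<1
\]
for large $D$. Thus every such minor vanishes.
\end{proof}

{\bf A lattice of smaller rank}: We apply Lemma \ref{zero} to $\Phi$ and to
\[
\Sigma=\{(\bb,f(\bb)):\ \bb\in\Lambda,\ |\bb|\le D/m\},
\]
using the coordinates $(b_j)_{j\in J}$. It gives a subgroup $G'=E\times G''$. Let $\Lambda'$ be the set of $\bb\in\Lambda$ with $(\bb,f(\bb))\in G'$. The group $\Lambda/\Lambda'$ is torsion-free because $f>0$, and it is non-trivial by Lemma \ref{nontrivial}. Let $t\ge1$ be its rank, so that $\dim E\ge d-t$. The number $\nu$ of classes modulo $\Lambda'$ which meet the ball $|\bb|\le D/m$ satisfies
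\begin{equation}\label{nu}
\nu\ll D^{d-\dim E}\le D^t .
\end{equation}

The subgroup $\Lambda'$ may depend on $D$, but it belongs to a finite list. To see this, fix a basis of $\Lambda$, and suppose that $t$ of its vectors generate a subgroup of finite index $I$ in $\Lambda/\Lambda'$. The sums of at most $R$ basis vectors, with signs, meet at least $\min\{I,R\}$ cosets of this subgroup. Adding combinations of the $t$ chosen vectors and taking $R\asymp D$, we get $\nu\gg\min\{I,D\}D^t$. So $I$ is bounded, by \eqref{nu}. These indices $I$ are the absolute values of the non-zero Pl\"ucker coordinates of $\Lambda'$, and our assertion follows.

We may thus let $D$ tend to infinity with $\Lambda'$ fixed. Then
\[
\nu\sim\omega_t\,(D/m)^t\,\frac{\det\Lambda'}{\det\Lambda},
\]
where $\omega_t\ge m^{-t/2}$ is the volume of the unit ball of $\mathbb R^t$. By \eqref{nu}, $\dim E=d-t$, so $E$ is the span of $\Lambda'$ and we can take $J'=J(\Lambda')\subset J$ in Lemma \ref{zero}. As $(d+1)!/(d-t)!\le m^{t+1}$, that lemma gives
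\[
\frac{\det\Lambda'}{\det\Lambda}\le5m^{t+1}m^{3t/2}\prod_{j\in J\setminus J'}\frac{Am^{3/2}}{w_j}\le\prod_{j\in J\setminus J'}\frac{\Theta}{w_j}.
\]
Hence $\Pi(\Lambda')\le\Pi(\Lambda)<1$, which contradicts the minimality of $d$.
\end{proof}

\bigskip
\section{Hausdorff dimension}

\begin{proof}[Proof of Theorem \ref{dimension}]
The lower bound is \cite[Theorem 5]{BLR} for $v>B$, and it is trivial for $v\le B$. For the upper bound, fix $1<u<v$ and put
\[
\beta=\frac{\log B}{\log v},\qquad s=\Big(\frac{\max\{0,1-\beta\}}{1+\beta}\Big)^2 .
\]
It is enough to show that $\dim_H([u,v]\cap F(B,y))\le s'\log v/\log u$ for every $s'>s$.

We discard the countably many $x$ for which some $\|x^n-y_n\|$ vanishes. For any other $x\in[u,v]\cap F(B,y)$, let $n_1<n_2<\cdots$ be the indices at which $\|x^n-y_n\|$ reaches a new minimum. After deleting finitely many of them, we have
\begin{equation}\label{record}
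\|x^{n_k}-y_{n_k}\|<B^{1-n_{k+1}}\qquad(k\ge1).
\end{equation}
By countable stability of the dimension, we may regard $n_1$ as fixed. Put
\[
G_k=\sum_{i<k}\max\{0,(1-\beta)n_{i+1}-n_i\}.
\]

\smallskip
{\bf Choice of scales}: We claim that
\begin{equation}\label{scale}
G_k\le s'(n_k+\beta n_{k+1})\quad\text{for infinitely many }k.
\end{equation}
This is clear if $\beta\ge1$. If $\beta<1$, we have the identity
\[
s(1+\beta\rho)(\rho-1)-\big((1-\beta)\rho-1\big)=\frac{\beta\,((1-\beta)\rho-2)^2}{(1+\beta)^2}.
\]
Write $g_k=G_k/n_k$ and $\rho_k=n_{k+1}/n_k$. If \eqref{scale} fails, then $g_k>s'(1+\beta\rho_k)$ for large $k$, and the identity gives
\[
\rho_k(g_k-g_{k+1})=g_k(\rho_k-1)-\max\{0,(1-\beta)\rho_k-1\}\ge(s'-s)(\rho_k-1).
\]
This is impossible, since $g_k\ge0$ and $\sum(1-1/\rho_k)$ diverges.

\smallskip
{\bf The covering}: Let $k$ satisfy \eqref{scale}, and put $p=n_k$, $q=n_{k+1}$. Define $1=k_1<\cdots<k_t=k$ by letting $k_{i+1}$ be the largest index not exceeding $k$ with
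\[
n_{k_{i+1}}\le\max\{n_{k_i+1},(1+\beta)n_{k_i}\}.
\]
Write $p_i=n_{k_i}$ and $q_i=n_{k_i+1}$. Then $p_{i+2}>(1+\beta)p_i$, so $t=O(\log q)$. For given $q$, there are thus $\e^{O(\log^2q)}$ possible lists $(p_i,q_i)_{i\le t}$.

Fix such a list. By \eqref{record}, the integer nearest to $x^{p_i}-y_{p_i}$ confines $x^{p_i}$ to an interval of length $2B^{1-q_i}$. It therefore confines $x^{p_{i+1}}$ to an interval of length
\[
2Bq\,v^{p_{i+1}-p_i-\beta q_i}\le2Bq\,v^{\max\{0,(1-\beta)q_i-p_i\}} .
\]
The last exponents, for $i<t$, have sum at most $G_k$. Hence, for given $(p,q)$, there are at most $\e^{O(\log^2q)}v^{s'(p+\beta q)}$ possibilities for the integer nearest to $x^p-y_p$. Each of them confines $x$ to an interval of length $O(u^{-(p+\beta q)})$. Every $x$ under consideration lies in such intervals for arbitrarily large $q$, and
\[
\sum_{q\ge2}\ \sum_{p<q}\e^{O(\log^2q)}\,v^{s'(p+\beta q)}\,u^{-\sigma(p+\beta q)}<\infty
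\]
whenever $\sigma>s'\log v/\log u$. This gives the required bound.
\end{proof}

\end{document}
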